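\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oish}{\widetilde{O}}
\newcommand{\Omegaish}{\widetilde{\Omega}}
\newcommand{\past}{\operatorname{Past}}
\newcommand{\fut}{\operatorname{Fut}}
\newcommand{\cost}{\operatorname{cost}}

\title{Improved Bounds for Bridge-Free Path Systems\\ and Almost Tight Distance Preservers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bodwin, Hoppenworth, and Trabelsi showed that the worst-case size of a reachability preserver is governed by $\beta(n,p,\infty)$, the maximum size of a bridge-free system of $p$ paths on $n$ nodes. Its ordered variant $\beta^*(n,p,\infty)$ plays the same role for online preservers. We prove the following bounds for all $p\le n^2$.
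\begin{itemize}
\item We improve the upper bound on $\beta(n,n^t,\infty)$ polynomially for every $1/2<t<2$. At $p=n$ the exponent drops from $1.293$ to $6/5$, against a lower bound of $7/6$.
\item We show that $\beta^*(n,p,\infty)=n^{o(1)}(n^{2/3}p^{2/3}+n)$.
\item We show that weighted undirected graphs and weighted DAGs have distance preservers on $n^{o(1)}(n^{2/3}p^{2/3}+n)$ edges. This matches the lower bound of Coppersmith and Elkin up to the $n^{o(1)}$ factor. For general directed weighted graphs we obtain $n^{o(1)}(n^{4/5}p^{3/5}+n)$.
\end{itemize}
\end{abstract}

\section{Introduction}

Given an $n$-node graph and $p$ demand pairs, how many edges must a subgraph keep in order to preserve reachability, or distance, between the demand pairs? Such subgraphs are called \emph{reachability preservers} \cite{AB18} and \emph{distance preservers} \cite{CE06}. Bodwin, Hoppenworth, and Trabelsi \cite{BHT} related both questions to a forbidden pattern problem for path systems. This paper gives a new method for proving upper bounds for that problem.

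\subsection{Bridge Girth and Prior Bounds}

\begin{definition}[Path Systems and Bridges \cite{BHT}]
A path system $S=(V,\Pi)$ consists of a node set $V$ and a multiset $\Pi$ of paths, each a sequence of distinct nodes. Its size is $\|S\|=\sum_{\pi\in\Pi}|\pi|$. We write $x<_\pi y$ if $x$ precedes $y$ on $\pi$.

A $k$-bridge, for $k\ge2$, consists of distinct nodes $v_1,\dots,v_k$ and distinct paths $\pi_1,\dots,\pi_k$ with $v_i<_{\pi_i}v_{i+1}$ for $i<k$ and $v_1<_{\pi_k}v_k$. We call $\pi_k$ its river and the other paths its arcs. When $\Pi$ is totally ordered, a bridge is ordered if its river comes after all its arcs.
\end{definition}

Let $\beta(n,p,k)$ be the largest size of a system with $n$ nodes, $p$ paths, and no bridge on at most $k$ paths. Define $\beta^*(n,p,k)$ likewise, forbidding only ordered bridges. The worst-case size of a reachability preserver is $\Theta(\beta(n,p,\infty))$ \cite{BHT}.

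Abboud and Bodwin \cite{AB18} proved an upper bound of $O(n^{2/3}p^{2/3}+n)$ on this quantity. Building on \cite{CE06}, they also proved a lower bound of $\Omega(n^{2/(j+1)}p^{(j-1)/j})$ for each positive integer $j$. The main upper bound of \cite{BHT} is
\[\beta(n,p,4)=O\big(n^{3/4}p^{1/2}+n^{5/8}p^{11/16}+n+p\big).\]
Bodwin and Le \cite{BL} reduced the second term to $n^{2-\sqrt2+o(1)}p^{1/\sqrt2}$, which to our knowledge is the best previous bound.

\subsection{New Extremal Bounds}

\subsubsection{New Upper Bounds for $\beta(n,p,\infty)$}

\begin{theorem}\label{thm:beta}
Let $p=n^t$ with $0\le t\le2$. Then $\beta(n,p,\infty)\le n^{s(t)+o(1)}$, where $s(t)=1$ for $t\le 1/2$ and
\[s(t)=\frac{4+4t-2\sqrt{3t-1-t^2}}{5}\qquad\text{for }1/2\le t\le 2.\]
\end{theorem}

The function $s$ is convex, with $s(1)=6/5$ and $s(2)=2$. A simpler and slightly weaker statement is therefore
\[\beta(n,p,\infty)\le n^{o(1)}\big(n^{4/5}p^{2/5}+n^{2/5}p^{4/5}+n\big).\]
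Even this form improves on \cite{BL} for every $1/2<t<2$; see Table \ref{tbl:exp}. By the reductions of \cite{BHT}, the same bounds hold for reachability preservers and path oracles.

\begin{table}[h]
\centering
\begin{tabular}{lccc}
\hline
 & $p=n^{2/3}$ & $p=n$ & $p=n^{3/2}$\\
\hline
Upper bound \cite{BHT} & 1.083 & 1.313 & 1.656\\
Upper bound \cite{BL} & 1.083 & 1.293 & 1.646\\
\textbf{Theorem \ref{thm:beta}} & \textbf{1.035} & \textbf{1.200} & \textbf{1.553}\\
Lower bound \cite{AB18,CE06} & 1.000 & 1.167 & 1.536\\
\hline
\end{tabular}
\caption{\label{tbl:exp}Exponents of $n$ in the bounds on $\beta(n,p,\infty)$, rounded to three places.}
\end{table}

The earlier upper bounds use only bridges on at most four paths. Theorem \ref{thm:beta} cannot be proved that way, since $\beta(n,n,4)=\Omega(n^{5/4})$ (Theorem \ref{thm:wenger}). In particular, $\beta(n,n,4)$ and $\beta(n,n,\infty)$ are polynomially separated.

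\subsubsection{Almost Tight Bounds for $\beta^*(n,p,\infty)$ and Distance Preservers}

For ordered systems, \cite{BHT} proved a lower bound of $\Omega(n^{2/3}p^{2/3}+n+p)$ and an upper bound of $O(\min\{n^{1/2}p,np^{1/2}\}+n+p)$. They showed that the lower bound is nearly tight at $p=n$ under a hypothesis on ordered Tur\'an numbers. We determine the exponent for all $p$, with no hypothesis.

\begin{theorem}\label{thm:star}
For $p\le n^2$, we have $\beta^*(n,p,\infty)=n^{o(1)}(n^{2/3}p^{2/3}+n)$.
\end{theorem}

This follows from a more general theorem about shortest paths. It makes no assumption on the magnitudes of the weights.

\begin{theorem}\label{thm:dp}
Every $n$-node graph with positive edge weights and $p\le n^2$ demand pairs has a distance preserver with
\begin{enumerate}
\item $n^{o(1)}(n^{2/3}p^{2/3}+n)$ edges, if the graph is undirected or a DAG;
\item $n^{o(1)}(n^{4/5}p^{3/5}+n)$ edges, if the graph is an arbitrary directed graph.
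\end{enumerate}
\end{theorem}

The first part almost matches the lower bound $\Omega(n^{2/3}p^{2/3}+n)$ of Coppersmith and Elkin \cite{CE06}, whose upper bound was $O(\min\{n^{1/2}p,np^{1/2}\}+n)$. It is new even for unweighted undirected graphs. There, Bodwin and Vassilevska Williams \cite{BV} proved $O(n^{2/3}p^{2/3}+np^{1/3})$ and conjectured $O(n^{2/3}p^{2/3}+n)$, and Chen, Chen, Tan, and Yang \cite{CCTY} recently proved $O(n^{8/9}p^{4/9})$ for $n^{1/2}\le p\le n$.

The second part improves the bound $O(\min\{n^{2/3}p,np^{1/2}\}+n)$ of \cite{Bod21,CE06} for $p=n^t$ with $1/3<t<2$. In both weighted settings, the previous upper bounds are the best that follow from consistent tiebreaking alone. Hoppenworth, Xu, and Xu \cite{HXX} asked whether they could be beaten.

\subsection{Technical Overview}

A densest counterexample to any of these bounds \emph{expands}: a $\mu$ fraction of its paths covers at least about a $\mu^\theta$ fraction of its nodes, for a certain constant $\theta$. We show that $\theta$ cannot be too small.

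A \emph{link} is a route that follows a long segment of one path, moves to a second path, and follows a long segment of that one. It is \emph{thin} if few nodes lie on routes between its endpoints that are at least as short. We first show that some fraction $M$ of all pairs of paths have thin links, where $1/M$ is a small power of $n$. We also show that $M$ can never be close to $1$.

We then increase $M$. If two thin links share a node in each of their two segments, we can combine the cheaper first part with the other second part, and the result is still thin. By expansion, this changes $M$ to $M^{2\theta}$. Repeating the step gives a contradiction when $\theta<1/2$, which proves Theorem \ref{thm:dp}. In a bridge-free system, a second operation replaces one path of a link by a nearly parallel path. The two operations together rule out some values $\theta>1/2$, which proves Theorem \ref{thm:beta}.

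Counting connections between pairs of paths is also the starting point of \cite{BHT,BL}. Our clustering steps label a set by its first element in a random order, as in Cohen \cite{Cohen}. Thin links were suggested by Macbeath regions in convex geometry, and the second operation by Wolff's hairbrush argument \cite{Wolff}, although we use no geometric results.

\subsection{Future Directions and Open Problems}

We do not determine the exponent of $\beta(n,p,\infty)$. At $p=n$ it lies between $7/6$ and $6/5$. Points and light-like lines in $\mathbb R^3$, ordered by time, form a bridge-free system. For such lines, $n^{6/5}$ is also the incidence bound that Sharir and Solomon \cite{SS} obtain by algebraic methods, under a non-degeneracy assumption. This special case is a natural place to look for further progress.

It also remains open to remove the $n^{o(1)}$ factors, and to decide whether the first bound of Theorem \ref{thm:dp} holds in all directed graphs.

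\section{Preliminaries on Path Systems}

We use the following terminology for a system $S=(V,\Pi)$ with $n$ nodes and $p$ paths.
\begin{itemize}
\item A \emph{flag} is a pair $(x,\sigma)$ with $x\in\sigma\in\Pi$. There are $m=\|S\|$ flags. The average degree $d$ and average length $\ell$ satisfy $nd=m=p\ell$.
\item The \emph{densities} of $A\subseteq V$ and $B\subseteq\Pi$ are $\mu(A)=|A|/n$ and $\mu(B)=|B|/p$. The number of flags in $A\times B$ is $e(A,B)$.
\item The \emph{segment} $\sigma[x,y]$ is the contiguous part of $\sigma$ from $x$ to $y$. We ignore rounding when cutting segments into equal parts.
\item A \emph{subsystem} is obtained by deleting nodes, paths, or flags.
\item We write $x\leadsto y$ if $y$ can be reached from $x$ by zero or more forward hops along paths. The system is \emph{acyclic} if $\leadsto$ is a partial order. Let $\past(x)=\{y:y\leadsto x\}$ and $\fut(x)=\{y:x\leadsto y\}$.
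\end{itemize}

We need the following known facts, all of which appear in \cite{BHT}.
\begin{itemize}
\item[(F1)] A system without $2$-bridges has size $O(\min\{n^{2/3}p,np^{1/2}\}+n+p)$. If any two paths share at most one node, the size is $O(\min\{n^{1/2}p,np^{1/2}\}+n+p)$.
\item[(F2)] $\beta(n,p,3)=O(n^{2/3}p^{2/3}+n+p)$.
\item[(F3)] Both $\beta(n,p,\infty)$ and $\beta^*(n,p,\infty)$ are attained, up to constant factors, by acyclic systems.
\end{itemize}

\begin{lemma}\label{lem:unique}
In an acyclic bridge-free system, if $x\le_\sigma y$ and $x\leadsto w\leadsto y$, then $w\in\sigma$.
\end{lemma}
\begin{proof}
Otherwise the walk through $w$ leaves $\sigma$ at a node $x'$ and next meets it at a node $y'$, using no hop of $\sigma$ in between. By acyclicity, $x'<_\sigma y'$. Take a walk from $x'$ to $y'$ along paths other than $\sigma$ with the fewest hops. Acyclicity implies that its nodes are distinct and that two hops along the same path could be merged. So it forms a bridge with river $\sigma$.
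\end{proof}

\subsection{Reduction to Expanding Systems}

\begin{definition}[Expanding Sequences]
Let $0<a,b<1$ and $a+b>1$. A sequence of path systems with $n\to\infty$ and $p\le n^2$ is $(a,b)$-expanding if the following hold for some constant $c>0$, where $\nu=n^{-c}$. We have $\ell,d\ge n^c$, every path has $\Theta(\ell)$ nodes, every node has degree $O(d)$, and
\begin{equation}\label{eq:exp}
e(A,B)\le O(m)\,(\mu(A)+\nu)^a(\mu(B)+\nu)^b\qquad\text{for all }A\subseteq V,\ B\subseteq\Pi.
\end{equation}
\end{definition}

\begin{lemma}[Expansion Lemma]\label{lem:reduce}
Let $0<t_0<2$. Let $\mathcal C$ be a class of systems, closed under subsystems, whose members have size $O(\min\{n^{1-t_0}p,np^{1/2}\}+n+p)$. Let $f(t)\ge\max\{1,t\}$ be a function on $[0,\infty)$ that is continuously differentiable on $(t_0,2)$. Suppose that on this interval
\[a(t):=f(t)-tf'(t)>0,\qquad b(t):=f'(t)>0,\qquad a(t)+b(t)\ge1.\]
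Then one of the following holds.
\begin{enumerate}
\item The members of $\mathcal C$ with $p\le n^2$ have size at most $n^{f(\log_np)+o(1)}$.
\item $\mathcal C$ contains an $(a,b)$-expanding sequence with $a>a(t)$ and $b>b(t)$ for some $t\in(t_0,2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the first statement fails, then for some $\eps>0$ the ratio $\|S\|/F(n,p)$ is unbounded on $\mathcal C$, where $F(n,p)=n^{(1+\eps)f(\log_np)}$. Take a sequence along which it tends to infinity. Replace each system by a subsystem, with at least two nodes and one path, that maximizes the ratio.

Now $m/\max\{n,p\}^{1+\eps}\to\infty$, so $n\to\infty$ and $\ell,d\ge n^\eps$. The assumed size bound gives $p=\Omega(n^{t_0+\eps})$ and $p^{1/2+\eps}=O(n)$. Passing to a subsequence, $\log_np$ converges to some $t\in(t_0,2)$.

The partial derivatives of $\log F$ in $\log n$ and $\log p$ are $(1+\eps)a(\log_np)$ and $(1+\eps)b(\log_np)$. Let $(a',b')=(1+\eps/2)(a(t),b(t))$. By maximality and continuity, there is a constant $0<c<\eps$ such that
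\[e(A,B)\le m\,\frac{F(|A|,|B|)}{F(n,p)}\le m\,\mu(A)^{a'}\mu(B)^{b'}\]
whenever both densities are at least $n^{-c}$. Taking $A=V$ and $B$ the longer half of the paths shows $b'\le1$, and similarly $a'\le1$. Put $(a,b)=(1+\eps/3)(a(t),b(t))$. Then $a,b<1$, and enlarging small sets proves \eqref{eq:exp}.

For a large constant $K$, the nodes of degree above $Kd$ and the paths of length above $K\ell$ have density at most $1/K$. By \eqref{eq:exp} they carry at most $m/4$ flags. Delete these flags, and then delete all paths with fewer than $\ell/4$ nodes. At least $m/2$ flags remain, so all parameters change by constant factors only.
\end{proof}

\section{Thin Links}\label{sec:links}

Fix an $(a,b)$-expanding sequence, and set
\[\theta=\frac{1-b}{a}\in(0,1),\qquad D=\frac{b}{a+b-1}>1.\]
All statements concern sufficiently large members $S$ of this sequence. A parameter is \emph{small} if it equals $n^{-\eta}$ for a constant $\eta>0$ that is sufficiently small in terms of $a,b,c$. An $O(1)$ in an exponent depends only on $a,b$. The notation $\Oish,\Omegaish$ hides powers of $\log n$.

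A \emph{quasimetric} for $S$ is a function $\rho:V\times V\to[0,\infty]$ that vanishes on the diagonal, obeys the triangle inequality, and satisfies $\rho(x,z)=\rho(x,y)+\rho(y,z)<\infty$ whenever $x\le_\sigma y\le_\sigma z$. We assume that we are in one of two cases.
\begin{itemize}
\item[(R)] $S$ is acyclic and bridge-free, and $\rho(x,y)$ is $0$ if $x\leadsto y$ and $\infty$ otherwise.
\item[(G)] $S$ has a finite quasimetric $\rho$ with the following property. For all nodes $x,z$, at most one path $\sigma$ has a node $y>_\sigma x$ with $\rho(x,y)+\rho(y,z)=\rho(x,z)$. We call such systems \emph{geodesic}.
\end{itemize}
In case (R), fact (F2) gives $(nd)(p\ell)^2=O(n^2p^2)$, that is,
\begin{equation}\label{eq:three}
d\ell^2=O(n).
\end{equation}

Fix a small parameter $\zeta$, and define the \emph{ellipse} $E(x,z;r)=\{y:\rho(x,y)+\rho(y,z)\le r\}$.

\begin{definition}[Links]
A link $L$ consists of paths $\sigma,\pi$, possibly equal, and segments $X=\sigma[x_1,x_2]$ and $Z=\pi[z_1,z_2]$ such that
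\[\cost(L):=\rho(x_1,x_2)+\rho(x_2,z_1)+\rho(z_1,z_2)<\infty.\]
It is thin if its ellipse $E(L):=E(x_1,z_2;\cost(L))$ has density at most $2\zeta$.

A random link is $M$-spread if it is always thin, its segments always have $\Omega(\ell)$ nodes, and for all fixed paths $\sigma_0,\pi_0$,
\[\Pr[\sigma=\sigma_0]=\Oish(1/p),\qquad\Pr[\pi=\pi_0]=\Oish(1/p),\qquad\Pr[\sigma=\sigma_0,\pi=\pi_0]=\Oish\Big(\frac1{Mp^2}\Big).\]
\end{definition}

An $M$-spread link is also $M'$-spread for every $M'\le M$.

\subsection{Technical Lemma: Domination by Few Flags}

A \emph{budget} on a set $\Phi$ of flags is a function $R:\Phi\to[0,\infty)$ such that $\rho(x,y)+R(y,\sigma)\le R(x,\sigma)$ whenever $x<_\sigma y$ and both flags lie in $\Phi$. We say that $(x,\sigma)$ \emph{dominates} $(y,\pi)$ if
\[\rho(x,y)+R(y,\pi)\le R(x,\sigma).\]
Domination is reflexive and transitive. Two flags on the same path are always comparable, and so are two flags at the same node.

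\begin{lemma}\label{lem:dom}
Let $C=8/(a+b-1)$ and let $\delta$ be small. Given a budget on $\Phi$ and any function $T:\Phi\to[0,1]$, there is a set $H\subseteq\Phi$ with $|H|\le\delta^{-C}$ and the following property. All but $\delta m$ flags $\phi\in\Phi$ are dominated by some $h\in H$ with $|T(h)-T(\phi)|\le\delta$.
\end{lemma}
\begin{proof}
Cut $[0,1]$ into $O(1/\delta)$ intervals of length at most $\delta$. Let $N(\phi)$ be the set of flags that dominate $\phi$ and whose $T$-value lies in the same interval as $T(\phi)$. Order $\Phi$ uniformly at random, and color $\phi$ by the first element of $N(\phi)$.

A nested family of sets has $O(\log n)$ distinct first elements in expectation. Indeed, if we insert elements one at a time, the $i$th changes the first element with probability $1/i$. For flags on one path with $T$-values in one interval, the sets $N(\phi)$ are nested, and the same holds at one node. We may thus fix an order in which both the average path and the average node see $O(\delta^{-1}\log n)$ colors.

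Call a flag \emph{rare} if its color appears fewer than $\delta^3\ell$ times on its path, or fewer than $\delta^3d$ times at its node. There are $O(\delta^2m\log n)$ rare flags.

Put $\xi=\delta^C\ge\nu$, and let $H$ be the set of colors used at least $\xi m$ times. Bundle the other colors into $O(1/\xi)$ groups, each used at most $2\xi m$ times in total. The non-rare flags of a group lie on a set of nodes and a set of paths of density at most $2\xi/\delta^3$ each. By \eqref{eq:exp}, the number of non-rare flags in all groups together is
\[O\big(m\,\xi^{-1}(\xi/\delta^3)^{a+b}\big)=O\big(m\,\xi^{a+b-1}\delta^{-6}\big)=O(\delta^2m).\]
So all but $\delta m$ flags have their color in $H$.
\end{proof}

\begin{corollary}\label{cor:pairs}
If $\delta$ is small and $|\Phi|\ge\delta m$, then for any budget there are at least $\delta^{O(1)}m^2$ pairs $(h,\phi)\in\Phi^2$ in which $h$ dominates $\phi$.
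\end{corollary}
\begin{proof}
Call a flag weak if it dominates fewer than $\delta^{2C+2}m$ flags. Suppose there are at least $\delta m/2$ weak flags. Apply Lemma \ref{lem:dom} to them, with parameter $\delta^2$ and constant $T$. Then one of them dominates at least $(\delta/2-\delta^2)\delta^{2C}m$ flags, a contradiction. So at least $\delta m/2$ flags are not weak.
\end{proof}

\subsection{Existence of Spread Links}

\begin{lemma}\label{lem:start}
There is a $\zeta^{O(1)}$-spread link.
\end{lemma}
\begin{proof}
Let $\Pi'$ be any set of at least $p/2$ paths. In Steps 1--3 we show that at least $\zeta^{O(1)}p^2$ ordered pairs from $\Pi'$ have thin links with segments of $\Omega(\ell)$ nodes.

\paragraph{Step 1: Short segments with small ellipses.}
We find $\Omega(\zeta p)$ paths $\sigma\in\Pi'$, each with a segment $Y_\sigma$ of $\Omega(\ell)$ nodes and a number $r_\sigma>0$, such that
\begin{equation}\label{eq:short}
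\rho(x,x')\le r_\sigma\quad\text{and}\quad\mu\big(E(x,x';20r_\sigma)\big)<\zeta\qquad\text{for all }x\le_\sigma x'\text{ in }Y_\sigma.
\end{equation}
In case (R), take $Y_\sigma=\sigma$ and $r_\sigma=1$. By Lemma \ref{lem:unique} and \eqref{eq:three}, these ellipses have only $O(\ell)=O(\sqrt n)$ nodes.

In case (G), we will replace $\rho$ by one of the $2n$ quasimetrics
\[\rho^+_y(x,x')=\rho(x,x')+\rho(x',y)-\rho(x,y),\qquad\rho^-_y(x,x')=\rho(y,x)+\rho(x,x')-\rho(y,x').\]
Each differs from $\rho$ by a potential difference. So the replacement preserves every set of the form $E(x,z;\rho(x,z)+\tau)$, as well as the ellipse of every link.

Let $q_0,q_1,q_2$ be the first, middle, and last nodes of $\sigma$. For $i=1,2$, let $\tau_i\ge0$ be least such that
\[E_i:=E\big(q_{i-1},q_i;\rho(q_{i-1},q_i)+\tau_i\big)\]
has density at least $\zeta$. Every $y\in E_2$ satisfies
\[\rho(q_0,q_1)+\rho(q_1,y)\le\rho(q_0,q_2)-\rho(y,q_2)+\tau_2\le\rho(q_0,y)+\tau_2,\]
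that is, $\rho_y^+(q_0,q_1)\le\tau_2$. Symmetrically, every $y\in E_1$ satisfies $\rho^-_y(q_1,q_2)\le\tau_1$.

If $\tau_2=0$, then $\rho(x,q_1)+\rho(q_1,y)=\rho(x,y)$ for all $x<_\sigma q_1$ and $y\in E_2$. These are $\Omega(\ell\zeta n)$ pairs $(x,y)$, and by (G) different paths give different pairs. So only $O(n/(\zeta\ell))=O(p/(\zeta d))=o(p)$ paths have $\tau_2=0$, and we discard them.

For each remaining path, choose $i$ with $\tau_i=\max\{\tau_1,\tau_2\}>0$. At least $\zeta n$ of the $2n$ quasimetrics give the half $\sigma[q_{i-1},q_i]$ length at most $\tau_i$. By averaging, one quasimetric does so for $\Omega(\zeta p)$ paths, and we replace $\rho$ by it. For each of these paths put $r_\sigma=\tau_i/40$. Cut the chosen half into $40$ parts with equally many nodes, and let $Y_\sigma$ be the part of least $\rho$-length. For $x\le_\sigma x'$ in $Y_\sigma$ we have $\rho(x,x')\le r_\sigma$ and
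\[E(x,x';20r_\sigma)\subseteq E\big(q_{i-1},q_i;\rho(q_{i-1},q_i)+\tau_i/2\big).\]
The minimality of $\tau_i$ now gives \eqref{eq:short}.

\paragraph{Step 2: A common small container.}
Write $B^+(x,r)=\{y:\rho(x,y)\le r\}$ and $B^-(x,r)=\{y:\rho(y,x)\le r\}$. On the flags of the segments $Y_\sigma$, define
\[R^+(x,\sigma)=r_\sigma+\rho(x,\text{last node of }Y_\sigma),\qquad T^+(x,\sigma)=\mu\big(B^+(x,5R^+(x,\sigma))\big).\]
Then $R^+$ is a budget, and $r_\sigma\le R^+(x,\sigma)\le2r_\sigma$. Define $R^-,T^-$ in the same way with all directions reversed. Apply Lemma \ref{lem:dom} and its mirror image with $\delta=\zeta^2$, obtaining sets $H^+$ and $H^-$.

The exceptional flags can fill the first or last fifth of only $O(\zeta^2p)$ segments. By the pigeonhole principle, there are $h^+\in H^+$, $h^-\in H^-$, and a set $\Pi''$ of at least $\zeta^{O(1)}p$ paths with the following property. For each $\sigma\in\Pi''$, the flag $h^+$ dominates a flag $(x_\sigma,\sigma)$ in the first fifth of $Y_\sigma$, and their $T^+$-values differ by at most $\zeta^2$. The mirrored statement holds for $h^-$ and a flag $(x'_\sigma,\sigma)$ in the last fifth.

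Let $u,v$ be the nodes of $h^+,h^-$, and let $R_u,R_v$ be their budgets. Set
\[U=B^+(u,5R_u)\cap B^-(v,5R_v),\qquad r=\max_{\sigma\in\Pi''}r_\sigma\le\min\{R_u,R_v\}.\]
Take any $\sigma\in\Pi''$. By domination, $B^+(u,5R_u)$ contains $B^+(x_\sigma,5R^+(x_\sigma,\sigma))$, and their difference has density at most $\zeta^2$. The same holds on the other side. The intersection of the two smaller balls lies in $E(x_\sigma,x'_\sigma;20r_\sigma)$. Hence $\mu(U)\le\zeta+2\zeta^2\le2\zeta$.

\paragraph{Step 3: Many links in the container.}
Apply Corollary \ref{cor:pairs} to the flags in the middle fifths of the segments $Y_\sigma$, $\sigma\in\Pi''$, with budget $\rho(x,\text{last node of }Y_\sigma)\le r$. Each pair of paths accounts for $O(\ell^2)$ pairs of flags. So for at least $\zeta^{O(1)}p^2$ pairs $(\sigma,\pi)$, there are nodes $y,y'$ in the middle fifths of $Y_\sigma,Y_\pi$ with $\rho(y,y')\le r$.

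For such a pair, the second fifth of $Y_\sigma$ and the fourth fifth of $Y_\pi$ form a link of cost at most $3r$. Every $w$ in its ellipse satisfies
\[\rho(u,w)\le\rho(u,x_\sigma)+\rho(x_\sigma,x_1)+\rho(x_1,w)\le R_u+r+3r\le5R_u,\]
and likewise $\rho(w,v)\le5R_v$. So the ellipse lies in $U$, and the link is thin.

\paragraph{Step 4: Balancing the marginals.}
Call a pair of paths linked if it has a thin link with segments as long as those just constructed. We have shown that every set of at least $p/2$ paths contains at least $Mp^2$ linked pairs, where $M=\zeta^{O(1)}\ge1/p$.

Take a maximal set $\mathcal L$ of linked pairs in which each path occurs at most $\lceil Mp\rceil$ times in each coordinate. If at least $p/2$ paths reach this limit in some coordinate, then $|\mathcal L|\ge Mp^2/4$. Otherwise $\mathcal L$ contains every linked pair among the other paths, so $|\mathcal L|\ge Mp^2$. A uniformly random pair in $\mathcal L$ therefore gives an $M$-spread link.
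\end{proof}

\subsection{A Limit on Spread}

\begin{lemma}\label{lem:stop}
There is a constant $\lambda=\lambda(a,b)>0$ such that no link is $\zeta^\lambda$-spread.
\end{lemma}
\begin{proof}
Suppose a link is $M$-spread with $M=\zeta^\lambda$, and draw $z$ uniformly from $Z$. Since degrees are $O(d)$, each value of $(\sigma,z)$ has probability $\Oish(d/(Mp^2\ell))=\Oish(1/(Mnp))$. So some node $z$ occurs together with $\Omegaish(Mp)$ different paths $\sigma$. For each of them, fix a link in the support with first path $\sigma$ and $z\in Z$.

The first segments of these links contain at least $M^2m$ flags. Give these flags the budget $R(x,\sigma)=\rho(x,x_2)+\rho(x_2,z)$, where $x_2$ is the last node of the segment on $\sigma$. Note that $R(x,\sigma)\ge\rho(x,z)$.

By Corollary \ref{cor:pairs}, some flag $(x,\sigma)$ dominates at least $M^{O(1)}m$ flags, which lie at $M^{O(1)}n$ or more distinct nodes $y$. Each such $y$ has $\rho(x,y)+\rho(y,z)\le R(x,\sigma)$. For the link $L$ fixed for $\sigma$, this gives
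\[\rho(x_1,y)+\rho(y,z_2)\le\rho(x_1,x)+R(x,\sigma)+\rho(z,z_2)\le\cost(L).\]
Since $L$ is thin, $M^{O(1)}\le2\zeta$. This is false when $\lambda$ is small enough.
\end{proof}

\subsection{The Exchange Step}

\begin{lemma}\label{lem:light}
Take an $M$-spread link with $\sqrt\nu\le M\le1$. Draw $z$ uniformly from a subsegment of $Z$ that has $\Omega(\ell)$ nodes and is determined by the link. There is $K=\Oish(1)$ such that, with probability at least $0.99$, the pair $(\sigma,z)$ takes a value whose probability is at most $K/(M^\theta np)$. The same holds for $(\pi,w)$, where $w$ is drawn from $X$ in the same way.
\end{lemma}

We call such values \emph{light}.

\begin{proof}
Let $P(\sigma,\pi)$ be the distribution of the two paths. Choose $K_0=\Oish(1)$ with $P(\sigma,\pi)\le K_0/(Mp^2)$ and $\sum_\pi P(\sigma,\pi)\le K_0/p$. The function $g_\sigma(\pi)=P(\sigma,\pi)Mp^2/K_0$ takes values in $[0,1]$ and has mean at most $M$.

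Let $A_\sigma$ be the set of nodes $z$ for which $(\sigma,z)$ is not light. The average of $\mu(A_\sigma)$ over all paths $\sigma$ is at most $M^\theta/K$. By \eqref{eq:exp} and concavity,
\[\sum_\pi g_\sigma(\pi)|\pi\cap A_\sigma|=\int_0^1e\big(A_\sigma,\{g_\sigma\ge\omega\}\big)\,\mathrm d\omega\le O(m)\,(\mu(A_\sigma)+\nu)^aM^b.\]
Sum over $\sigma$ and use concavity again. The probability of a value that is not light is at most
\[O\Big(\frac{K_0}{Mp^2\ell}\Big)\cdot pm\,\Big(\frac{M^\theta}{K}+\nu\Big)^aM^b=O(K_0)\Big(\frac1K+\frac{\nu}{M^\theta}\Big)^a,\]
because $\theta a+b=1$. Since $\nu/M^\theta\le\sqrt\nu$, this is below $0.01$ for a suitable $K=\Oish(1)$.
\end{proof}

\begin{lemma}[Exchange Lemma]\label{lem:swap}
Take an $M$-spread link with $\sqrt\nu\le M\le1$. Given the link, draw $w$ and $z$ independently and uniformly from the first halves of $X$ and $Z$. Suppose that $(w,z)$ lies in a fixed set $\Gamma$ of at most $\alpha n^2$ pairs with probability at least $1/2$. Then there is an $(M^{2\theta}/\alpha)$-spread link.
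\end{lemma}
\begin{proof}
Consider the event that $(w,z)\in\Gamma$ and that both $(\sigma,z)$ and $(\pi,w)$ are light. It has probability at least $1/4$. Remove from it every value of $(w,z)$ that contributes less than $1/(8\alpha n^2)$ to this probability. Let $Q$ be the distribution conditioned on the remaining event, which has probability at least $1/8$. Since $w$ and $z$ were independent given the link, the marginals of $Q$ satisfy
\[Q(\sigma,w,z),\ Q(\pi,w,z)=\Oish\Big(\frac1{M^\theta np\ell}\Big),\qquad Q(w,z)\ge\frac1{8\alpha n^2}\]
on its support.

Draw $(w,z)$ from $Q$, and then draw two links $L,L'$ independently from $Q$ conditioned on $(w,z)$. Primes refer to $L'$. Put
\[\tau=\rho(w,x_2)+\rho(x_2,z),\qquad\tau'=\rho(w,x_2')+\rho(x_2',z).\]
If $\tau'\le\tau$, output the link with segments $\sigma'[w,x_2']$ and $\pi[z,z_2]$. Otherwise do the same with $L$ and $L'$ interchanged. Both segments have $\Omega(\ell)$ nodes.

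We check thinness when $\tau'\le\tau$; the other case is symmetric. The output has cost $\tau'+\rho(z,z_2)$. So each $y$ in its ellipse satisfies
\[\rho(x_1,y)+\rho(y,z_2)\le\rho(x_1,w)+\tau+\rho(z,z_2)\le\cost(L),\]
and hence $y\in E(L)$.

The output pair is $(\sigma',\pi)$ or $(\sigma,\pi')$, and these two pairs have the same distribution. Its marginals are $\Oish(1/p)$, and it gives a fixed pair $(\sigma_0,\pi_0)$ probability
\[\sum_{w\in\sigma_0,\,z\in\pi_0}\frac{Q(\sigma_0,w,z)\,Q(\pi_0,w,z)}{Q(w,z)}=\Oish\Big(\frac{\ell^2\cdot\alpha n^2}{(M^\theta np\ell)^2}\Big)=\Oish\Big(\frac{\alpha}{M^{2\theta}p^2}\Big),\]
where the sum is over the support of $Q$.
\end{proof}

\begin{corollary}\label{cor:half}
Every $(a,b)$-expanding sequence of geodesic systems has $a+2b\le2$.
\end{corollary}
\begin{proof}
Otherwise $2\theta<1$. Start from the link given by Lemma \ref{lem:start}, and repeatedly apply Lemma \ref{lem:swap} with $\Gamma=V\times V$. Each application replaces $M$ by $M^{2\theta}$. After a constant number of steps we have $M\ge\zeta^\lambda$, contradicting Lemma \ref{lem:stop}.
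\end{proof}

\section{Bounds on $\beta$}

We keep the notation of Section \ref{sec:links} and work in case (R). Here the ellipse of a link is $\fut(x_1)\cap\past(z_2)$.

\subsection{Cells and Rerouting}

\begin{lemma}[Cell Lemma]\label{lem:cells}
Let $\alpha\le1$ satisfy $\alpha^D\ge\sqrt\nu$, and let $K=\Oish(1)$. There is a partition of $V$ into cells with the following properties, where $W(y)$ denotes the cell containing $y$.
\begin{enumerate}
\item Each cell $W$ has nodes $u_W,v_W$ with $u_W\leadsto y\leadsto v_W$ for all $y\in W$. Both $\past(v_W)\setminus\past(u_W)$ and $\fut(u_W)\setminus\fut(v_W)$ have density at most $\alpha$.
\item All but $m/K$ flags $(y,\sigma)$ are \emph{normal}, meaning that
\[\mu(W(y))=\Omegaish(\alpha^D)\qquad\text{and}\qquad|\sigma\cap W(y)|=\Oish\big(\mu(W(y))^{1/D}\ell\big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Divide $V$ into $O(1/\alpha)$ slabs, on each of which $\mu(\past(y))-\mu(\fut(y))$ varies by at most $\alpha$. Order $V$ at random. Label $y$ by the pair $(u,v)$, where $u$ and $v$ are the first nodes of $\past(y)$ and $\fut(y)$ that lie in the slab of $y$. The cells are the label classes.

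Since $u\leadsto v$ and these nodes share a slab, the two densities in the first property sum to at most $\alpha$. Pasts and futures are nested along each path. So, as in Lemma \ref{lem:dom}, we may fix an order in which the average path meets $O(\alpha^{-1}\log n)$ cells.

Let $1/\delta$ be a large power of $\log n$. Only $O(\delta m\log n)$ flags have $|\sigma\cap W(y)|<\delta\alpha\ell$. Next, for each power of two $\omega$ with $\delta\alpha/2\le\omega=O(1)$, consider the flags with
\[\omega\ell\le|\sigma\cap W(y)|<2\omega\ell\qquad\text{and}\qquad\mu(W(y))<\xi:=\delta\omega^D.\]
Note that $\nu\le\xi\le1$. Bundle the cells of density below $\xi$ into $O(1/\xi)$ groups of density at most $2\xi$. A group carries $O(\xi m)$ flags, so the paths with at least $\omega\ell$ nodes in it have density $O(\xi/\omega)$. By \eqref{eq:exp}, the number of flags under consideration is
\[O\big(m\,\xi^{-1}\xi^a(\xi/\omega)^b\big)=O(\delta^{a+b-1}m).\]
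There are $O(\log n)$ values of $\omega$. So for a suitable $\delta$, we have excluded at most $m/K$ flags in total. All other flags are normal.
\end{proof}

\begin{lemma}[Rerouting Lemma]\label{lem:reroute}
Suppose there is an $M$-spread link with $\sqrt\nu\le M\le1$. Let $\alpha\le1$ satisfy $\alpha^D\ge\sqrt\nu$. Then there is an $M'$-spread link, where
\[M'=\min\big\{M^{2\theta}/\alpha,\ M^\theta\alpha^{D-2}\big\}.\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:cells}, with $K$ a sufficiently large power of $\log n$. Given the link, independently and uniformly draw $w$ from the first quarter of $X$, $y$ from the third quarter of $X$, and $z$ from the first half of $Z$. Always $y\leadsto z$. By the first property of the cells, the set
\[\Gamma=\{(y,z):y\leadsto z,\ v_{W(y)}\not\leadsto z\}\]
has at most $\alpha n^2$ pairs. Suppose $(y,z)\in\Gamma$ with probability at least $1/2$. Then we replace $X$ by its second half, which preserves thinness, and Lemma \ref{lem:swap} finishes the proof. So assume that $v_{W(y)}\leadsto z$ with probability at least $1/2$.

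\paragraph{Classes of triples.}
Fix a constant $\eps_0>0$ such that the sampled segment $\sigma[w,y]$ always has at least $\eps_0\ell$ nodes. Call any triple $(\sigma,w,y)$ with $w<_\sigma y$ \emph{admissible} if $\sigma[w,y]$ has at least $\eps_0\ell$ nodes and $(y,\sigma)$ is normal. Partition the admissible triples into classes according to the pair $(w,W(y))$.

For a fixed cell $W$, only $O(\alpha n)$ classes $(w,W)$ are nonempty. To see this, take a triple $(\sigma,w,y)$ in such a class, so that $w\in\past(v_W)$. At most $\alpha n$ such nodes $w$ lie outside $\past(u_W)$. If instead $w\leadsto u_W$, then $u_W\leadsto y$ and Lemma \ref{lem:unique} give $u_W\in\sigma$. By \eqref{eq:three}, the paths through $u_W$ contain only $O(d\ell)=O(n/\ell)=O(\alpha n)$ nodes.

Call the class $(w,W)$ \emph{large} if it has at least $d\ell\,\mu(W)/(K\alpha)$ triples. The other classes together have at most
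\[\sum_WO(\alpha n)\cdot\frac{d\ell\,\mu(W)}{K\alpha}=O(p\ell^2/K)\]
triples. There are also only $O(p\ell^2/K)$ triples in which $(y,\sigma)$ is not normal. Each triple is sampled with probability $\Oish(1/(p\ell^2))$, where the hidden factor does not depend on $K$. So with probability at least $1/4$, all of the following hold:
\begin{itemize}
\item the triple $(\sigma,w,y)$ is admissible and its class is large;
\item $v_{W(y)}\leadsto z$;
\item $(\pi,w)$ is light, in the sense of Lemma \ref{lem:light}.
\end{itemize}
We condition on this event.

\paragraph{The new link.}
Draw $(\sigma',w,y')$ uniformly from the class $(w,W)$ of $(\sigma,w,y)$. Output the segments $\sigma'[w,y']$ and $\pi[z,z_2]$. They form a link, because $y'\leadsto v_W\leadsto z$. It is thin, because $\fut(w)\subseteq\fut(x_1)$. Both segments have $\Omega(\ell)$ nodes.

Uniform resampling within classes does not increase the maximum probability of a triple. So both marginals are still $\Oish(1/p)$. Given everything sampled before $\sigma'$, normality bounds the probability of each value of $\sigma'$ by
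\[\Oish\Big(\frac{\mu(W)^{1/D}\ell}{d\ell\,\mu(W)/\alpha}\Big)=\Oish\Big(\frac{1}{\alpha^{D-2}d}\Big).\]
Here we used $D>1$ and $\mu(W)=\Omegaish(\alpha^D)$. Summing over the $O(\ell)$ choices of $w\in\sigma_0$, and using lightness and $nd=p\ell$, we get
\[\Pr[\sigma'=\sigma_0,\pi=\pi_0]=\Oish\Big(\ell\cdot\frac1{M^\theta np}\cdot\frac1{\alpha^{D-2}d}\Big)=\Oish\Big(\frac1{M^\theta\alpha^{D-2}p^2}\Big).\qedhere\]
\end{proof}

\subsection{Proof Wrapup}

\begin{proof}[Proof of Theorem \ref{thm:beta}]
By (F3), it suffices to consider the class of acyclic bridge-free systems. In such a system two paths share at most one node. By (F1), we may use Lemma \ref{lem:reduce} with $t_0=1/2$ and $f=s$, where we set $s(t)=t$ for $t\ge2$.

The graph of $s$ over $(1/2,2)$ is parametrized by $\kappa\in(0,\infty)$ as
\[t=\frac{2\kappa^2+2\kappa+1}{\kappa^2+2\kappa+2},\qquad s(t)=\frac{2\kappa^2+2\kappa+2}{\kappa^2+2\kappa+2}.\]
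Differentiating gives
\[a(t)=\frac{2\kappa+1}{\kappa^2+3\kappa+1},\qquad b(t)=\frac{\kappa^2+2\kappa}{\kappa^2+3\kappa+1},\]
so the hypotheses of the lemma hold. If the theorem fails, we obtain an $(a,b)$-expanding sequence in case (R), with $a>a(t)$ and $b>b(t)$ for some $\kappa$. Both $D$ and $\theta$ are strictly decreasing in $a$ and in $b$. Therefore
\[D<2+\kappa,\qquad\theta<\frac{1+\kappa}{1+2\kappa}.\]

Apply Lemma \ref{lem:reroute} with $\alpha=M^{\theta/(1+\kappa)}$. It turns an $M$-spread link into an $M^\gamma$-spread link, where
\[\gamma=\theta\cdot\frac{1+2\kappa}{1+\kappa}<1.\]
Start from $M=\zeta^{O(1)}$, as given by Lemma \ref{lem:start}, and iterate. Since $M$ only increases and $\alpha\ge M$, the hypotheses of Lemma \ref{lem:reroute} hold throughout when $\zeta$ is small. After a constant number of steps we have $M\ge\zeta^\lambda$, contradicting Lemma \ref{lem:stop}.
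\end{proof}

\subsection{Lower Bounds for Finite $k$}

The following construction puts an order on the lines of Wenger's graphs \cite{Wenger}.

\begin{theorem}\label{thm:wenger}
For every fixed $k\ge2$, we have $\beta(n,n,k)=\Omega(n^{1+1/k})$.
\end{theorem}
\begin{proof}
Take a prime $q=\Theta(n^{1/k})$ with $q^k\le n$. The nodes are the points of $\mathbb F_q^k$. The paths are all lines with a direction $(1,x,\dots,x^{k-1})$, $x\in\mathbb F_q$. Order each line by its first coordinate, viewed in $\{0,\dots,q-1\}$. There are $q^k$ paths, and the size is $q^{k+1}$.

A bridge on at most $k$ paths expresses a multiple of the river's direction as a combination of the arcs' directions. The coefficients of the arcs are positive integers with sum less than $q$. So each arc direction has a nonzero total coefficient in $\mathbb F_q$. Any $k$ distinct directions are linearly independent, and thus all arcs are parallel to the river. Then the first arc equals the river, a contradiction.
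\end{proof}

\section{Bounds on Distance Preservers and $\beta^*$}

We pass from graphs to path systems by recording new edges, as in the online arguments of \cite{BHT,BL}.

\begin{lemma}\label{lem:graph}
Every positively weighted $n$-node graph with $p$ demand pairs has a distance preserver with $\|S\|$ edges, for some geodesic system $S$ with $n$ nodes and at most $p$ paths. If the graph is undirected or a DAG, any two paths of $S$ share at most one node.
\end{lemma}
\begin{proof}
Perturb the weights so that all shortest paths are unique and are also shortest for the original weights. Let $P_1,P_2,\dots$ be the shortest paths of the reachable demand pairs. Let $\sigma_i$ be the subsequence of nodes at which $P_i$ departs along an edge used by no earlier $P_j$. The union of the $P_i$ is a distance preserver with $\sum_i|\sigma_i|$ edges.

Let $\rho$ be the perturbed distance, with $\infty$ replaced by one number larger than twice every finite distance. This is a finite quasimetric for the system $S$ of the paths $\sigma_i$. Suppose $x<_{\sigma_i}y$ and $\rho(x,y)+\rho(y,z)=\rho(x,z)$. Since $\rho(x,y)>0$, the node $z$ is reachable from $y$. So the unique shortest path from $x$ to $z$ passes through $y$, and it begins with the edge along which $P_i$ leaves $x$. That edge is new for only one index $i$, which proves (G).

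Taking $z=y$ in (G) shows that a geodesic system has no $2$-bridge. In a DAG, it follows that two paths share at most one node. In an undirected graph, suppose $x<_{\sigma_i}y$ and $x,y\in\sigma_j$ with $j<i$. Then $P_i$ and $P_j$ use the same edges between $x$ and $y$, which contradicts $x\in\sigma_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dp}]
We bound the systems given by Lemma \ref{lem:graph}. Subsystems of geodesic systems are geodesic, so by (F1) we may apply Lemma \ref{lem:reduce} as follows.
\begin{enumerate}
\item For geodesic systems in which two paths share at most one node, take $t_0=1/2$ and $f(t)=\max\{1,(2+2t)/3,t\}$. Then $(a(t),b(t))=(2/3,2/3)$.
\item For all geodesic systems, take $t_0=1/3$ and $f(t)=\max\{1,(4+3t)/5,t\}$. Then $(a(t),b(t))=(4/5,3/5)$.
\end{enumerate}
In both cases $a(t)+2b(t)=2$. If the claimed bound failed, there would be an expanding sequence of geodesic systems with $a+2b>2$. This contradicts Corollary \ref{cor:half}.
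\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:star}]
The lower bound is from \cite{BHT}. For the upper bound, by (F3) it suffices to consider an acyclic system $S$ with no ordered bridge. Following \cite{BHT}, we realize its paths as shortest paths: join consecutive nodes of the $i$th path by edges of weight $n^i$. The result is a DAG, and the paths are edge-disjoint because there are no $2$-bridges.

Consider any other route between the endpoints of the $i$th path. If it uses an edge of a later path, it is strictly longer. If it does not, it yields an ordered bridge, as in Lemma \ref{lem:unique}. So every path is the unique shortest path between its endpoints. A distance preserver for these endpoint pairs must therefore have at least $\|S\|-p$ edges. The first part of Theorem \ref{thm:dp} completes the proof, since $p\le n^{2/3}p^{2/3}$.
\end{proof}

\end{document}
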